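\documentclass[10pt]{article}

\usepackage{amssymb}
\usepackage[leqno]{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\K{\mathcal K}
\def\eps{\varepsilon}
\def\pr{\operatorname{pr}}

\begin{document}

\title{Inflation along nodal curves and \\ embeddings of long polydiscs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the longest polydisc $P(1,a)$ that embeds symplectically in a given
$4$-dimensional polydisc or ellipsoid, and find it exactly when the target is a
polydisc whose smaller factor has integer area. It follows that a polydisc never
fills the whole volume of a ball, of an ellipsoid, or of a different polydisc.
\end{abstract}

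\section{Introduction}

We start from the question of whether a long polydisc can fill a $4$-dimensional ball. Put
$$P(A,B)=\{\pi|z_1|^2\le A,\ \pi|z_2|^2\le B\},\qquad
E(\alpha,\beta)=\Bigl\{\frac{\pi|z_1|^2}{\alpha}+\frac{\pi|z_2|^2}{\beta}\le 1\Bigr\},$$
and $B^4(R)=E(R,R)$. Write $X'\preceq X$ if $X'$ embeds symplectically in $\lambda X$
for every $\lambda>1$, where $\lambda$ multiplies areas. Say that $X'$ {\it fills} $X$
if in addition the two volumes agree. Let $R(a)$ be the least $R$ with
$P(1,a)\preceq B^4(R)$. Volume gives $R(a)\ge\sqrt{2a}$, and multiple folding gives
$R(a)/\sqrt{2a}\to1$ as $a\to\infty$ \cite{Schlenk}. Every sufficiently long
ellipsoid fills a ball \cite{McDuff_Schlenk}. Polydiscs behave differently
(see corollary~\ref{no_filling}):

\begin{theorem}\label{intro_ball}
For every $a\ge1$,
$$\sqrt{2a}+\tfrac12<R(a)<\sqrt{2a}+\tfrac32 .$$
Moreover, $P(1,a)$ fills no ellipsoid, and no polydisc other than itself.
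\end{theorem}

\noindent
Hind and Lisi \cite{Hind_Lisi} proved that $R(2)=3$. Hutchings \cite{Beyond} proved that
$R(a)=1+a$ on $[1,2]$ and $R(a)=2+a/2$ on $[2,12/5]$, and he improved on the volume bound
for $a<8$. Christianson and Nelson \cite{CN} extended the second formula to
$a\le(5+\sqrt7)/3$. We know of no earlier lower bound beyond volume for $a\ge8$.

Behind this theorem is a method for estimating, from both sides, the quantity
$$\ell(X)=\sup\{a>0 : P(1,a)\preceq X\}.$$
For many targets the two estimates meet, or nearly meet. This is our main result
(see theorems~\ref{thm_polydisc} and \ref{thm_ellipsoid}):

\begin{theorem}\label{intro_main}
\begin{enumerate}
\item Let $2\le A\le B$ and write $A=n+\theta$ with $n\in\Z$ and $0\le\theta<1$. Then
$$n(B-1)+\theta\ \le\ \ell(P(A,B))\ \le\ n(B-1)+n\theta .$$
In particular, for an integer $n\ge2$ and a real number $B\ge n$,
$$P(1,a)\preceq P(n,B)\quad\text{if and only if}\quad a\le n(B-1).$$
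\item Let $\alpha,\beta\ge2$ be coprime integers and $g=(\alpha-1)(\beta-1)/2$. Then
$$g\le\ell(E(\alpha,\beta))\le g+1 .$$
\end{enumerate}
\end{theorem}

\noindent
Thus, as $B\to\infty$, the largest fraction of $P(A,B)$ that some $P(1,a)$ can occupy tends to
$\lfloor A\rfloor/A$. Guth \cite{Guth} solved the problem of embedding one polydisc in
another up to a constant factor. The sharp results known to us concern the range $A<2$,
where inclusion is optimal; see \cite{Beyond, Hind_Opshtein}, and \cite{Hind_Kerman} for
recent work on the related problem for Lagrangian tori. For $\theta=0$ the embedding in (1)
also comes from Traynor's wrapping construction \cite{Traynor, Schlenk}, so what is new in that
case is its optimality. We do not find the exact value of $\ell$ for the ball or for
$\theta>0$; section $9$ comments on the gap.

The embeddings are built with the technique of Hind and Ivrii \cite{HI}: straighten
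whatever crosses a symplectic surface into fibers of its standard neighborhood, inflate by
an explicit radial formula, rescale, and return to the original form by Moser's method.
The obstructions use the holomorphic rulings on which their paper also rests, together
with curves of high genus.

All embeddings are symplectic, and an embedding of a compact domain is understood to
extend to a neighborhood. Almost complex structures are smooth and tame.

\section{Standard compactifications}\label{models}

{\bf Polydiscs: }

The interior of $P(A,B)$ is the complement of
$D_\infty=\{\infty\}\times S^2\cup S^2\times\{\infty\}$ in $S^2\times S^2$ with a split form.
We denote the classes of the two rulings by $F$ and $G$, with $\omega(F)=A$ and
$\omega(G)=B$. The class $[\omega]$ is Poincar\'e dual to $BF+AG$.

\vskip5pt
\noindent
{\bf Balls and integral ellipsoids: }

Let $\alpha,\beta$ be coprime positive integers. Collapsing the characteristics on the boundary of
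$E(\beta,\alpha)$ gives the weighted projective plane $\C P(1,\alpha,\beta)$. The boundary
becomes a curve $D_\infty$ containing all orbifold points, and $[\omega]$ is dual to a curve
of weighted degree $\alpha\beta$. In the same way $B^4(R)$ gives $\C P^2$, with the
class $H$ of a line having area $R$.

\vskip5pt
\noindent
{\bf Smooth toric surfaces: }

We recall some facts from \cite{Fulton}. Take a smooth complete fan in the plane, with primitive
generators $v$ and corresponding divisors $D_v$. Let $\Delta$ be a convex lattice
polygon, possibly a segment or a point, whose support function
$h_\Delta(v)=\max_{u\in\Delta}\langle u,v\rangle$ is linear on each cone. Then
$C_\Delta=\sum h_\Delta(v)[D_v]$ is nef, its space of sections has dimension
$|\Delta\cap\Z^2|$, and $C_\Delta\cdot D_v$ is the lattice length of the face of $\Delta$
on which $v$ is maximal. Conversely, if an integer combination $\sum h(v)D_v$ meets
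every $D_v$ nonnegatively, then $h=h_\Delta$ for such a polygon. Nef line bundles are base point
free and have no higher cohomology. For a toric symplectic form, $\omega(D_v)$ is the affine length of the edge of
the moment polygon with outward normal $v$.

Let $\Omega$ be the triangle with vertices $(0,0)$, $(\alpha,0)$, $(0,\beta)$. Every compact
subset of the interior of $E(\alpha,\beta)$ embeds in $\operatorname{int}\Omega\times T^2$
\cite{Traynor, Schlenk}. Hence it embeds, away from $\bigcup D_v$, in any toric surface whose moment polygon contains $\Omega$.

\section{Holomorphic cycles}

In this section and the next two, $(M,\omega)$ is a closed smooth toric surface with a toric
K\"ahler form. A {\it $J$-cycle} is a finite, possibly empty, sum of irreducible closed
$J$-holomorphic curves with positive integer multiplicities. We topologize cycles as currents.
For $C\in H_2(M;\Z)$ put
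$$k(C)=\tfrac12\bigl(C\cdot C+c_1(C)\bigr).$$

We use two standard facts \cite{Gromov, Taubes, Notes, McDuff_Salamon}. Distinct irreducible
curves meet positively. A sequence of $J_j$-cycles of bounded area, with
$J_j\to J$, has a subsequence converging to a $J$-cycle, both as currents and in the
Hausdorff distance between supports. Consequently the $J$-cycles in a given class form a compact metrizable
space, on which the support varies continuously.

\begin{proposition}\label{continuum}
Let $C$ be a nef class with $C\cdot C>0$, let $J$ be any almost complex structure, and let
$x:[0,1]\to M^{k(C)}$ be continuous. There is a compact connected set $\K$ of pairs $(t,S)$,
projecting onto $[0,1]$, in which $S$ is a $J$-cycle of class $C$ containing all points of $x(t)$.
\end{proposition}

\begin{proof}
We use the results that underlie the Gromov invariant \cite{Taubes, McDuff_Lectures}.
Consider a generic almost complex structure and $k(C)$ generic points, or a generic path of such
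data. A cycle of class $C$ through the points then has disjoint embedded components.
Those of negative square are exceptional spheres, and only exceptional spheres and tori of square zero
can be multiple. If neither of these two types occurs, the cycles form a finite set,
and along the path they form a compact $1$-dimensional cobordism.

Here neither type occurs. An exceptional class is effective for the integrable structure, so it meets $C$
nonnegatively and cannot be one of the disjoint components. Since $C\cdot C>0$, some
component has positive square. Since $b^+=1$, there is no other component.

For the integrable structure, $|C|$ is a base point free linear system of dimension $k(C)$.
Exactly one member passes through $k(C)$ generic points, and it is smooth. It is cut out
transversely, because $c_1(C)>0$ and the points impose independent conditions. Hence the number of cycles
is odd for all generic data.

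Approximate the path $(J,x(t))$ by generic paths. For each of them, parity gives an arc of the
cobordism running from $t=0$ to $t=1$. A subsequence of these arcs converges in the Hausdorff sense, and
the limit is the required set $\K$.
\end{proof}

The rest of the paper is arranged as follows. In section $4$ we choose a complex structure on an
embedded $P(1,a)$ for which every cycle either crosses the polydisc in the short direction only, or spends
area nearly $a$ in the long direction. In the first case each marked point on the core of the
polydisc costs area nearly $1$. Cycles of high degree pass through more points than they can pay for in this way.

In section $5$ we begin with a completely reducible cycle and move its point constraints into the
polydisc. At some moment the cycle must pass from the first behavior to the second, and then it pays for both.
Forcing a curve to split by specializing points is a classical device in enumerative geometry; see for example \cite{CH}.

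Sections $6$ and $7$ construct embeddings. Inflation is due to Lalonde and McDuff \cite{LM}, and
we use it in the explicit form of \cite[\S\S6--7]{HI}. Inflation along singular configurations was developed
by McDuff and Opshtein \cite{MO}, and Opshtein \cite{Opshtein} found ellipsoids
in neighborhoods of singular divisors. The additional observation here is that each node of
an inflated curve adds one unit to the length of a polydisc which follows the curve.
The theorems are proved in section $8$.

\section{Cycles inside a polydisc}\label{local}

Fix an embedding of $P(1,a)$ in $M$, a number $K>0$, and $0<\eps<\min(1,a/2)$.
Put $r=\sqrt{1-\eps}$. Given $T>0$, radial changes of coordinates identify the polydisc with
$$P=\{|z|\le1\}\times\{|w|\le e^{T+1}\},\qquad \omega=\sigma_1+\sigma_2 .$$
Here $\sigma_1$ is the Euclidean area form in $z$ divided by $\pi$, and $\sigma_2$ is an area form in $w$, of
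total area $a$, chosen so that
$$\sigma_2=\frac{a-\eps}{2\pi T}\,ds\wedge d\varphi\qquad\text{for } w=e^{s+i\varphi},\quad 0\le s\le T.$$
Call $J$ {\it adapted} if $z$ and $w$ are $J$-holomorphic on $P$. Define
$$\Lambda=\{z=0,\ |w|<1\},\quad V_s=\{|z|\le r,\ |w|=e^s\},\quad Q=\{|z|\le r,\ |w|\le e^T\}.$$
A cycle $S$ is {\it vertical} if it misses $V_s$ for some $s\in[0,T]$. This is an open condition, and it passes to
subcycles. Put
$$\nu(S)=\int_{S\cap Q}\sigma_1 .$$
For adapted $J$, both $\sigma_1$ and $\sigma_2$ are nonnegative on $J$-cycles, so $0\le\nu(S)\le\omega(S)$.
The function $\nu$ is additive. It is also upper semicontinuous, being the infimum of
$\int_S\chi\sigma_1$ over cutoff functions $\chi\ge0$ equal to $1$ on $Q$.

\begin{lemma}\label{dichotomy}
If $T$ is large enough in terms of $a$, $K$ and $\eps$, then the following hold for every adapted $J$ and
every $J$-cycle $S$ with $\omega(S)\le K$.
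\begin{enumerate}
\item If $S$ is vertical and contains $k$ distinct points of $\Lambda$, then $\nu(S)\ge(1-\eps)k$.
\item If $S$ is not vertical, then $\omega(S)\ge\nu(S)+a-2\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $S$ misses $V_s$. Then $z$ maps the analytic curve $S\cap\{|z|<r,\ |w|<e^s\}$ properly to
the disc $\{|z|<r\}$. There are no compact curves in $P$, so this map is a finite branched cover.
Its fiber over $0$ has at least $k$ points, so its degree is at least $k$. The disc has
$\sigma_1$-area $1-\eps$, which proves (1).

For (2) we use the length--area method. Take the normalization of the support of $S$ in
$\{|z|<1,\ 1<|w|<e^T\}$, discard the components on which $w$ is constant, and call the result $S'$.
Ignore the countably many $s$ for which the circle $|w|=e^s$ contains the image of a discarded
component or a critical value of $w|_{S'}$. For the remaining $s\in(0,T)$, the set
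$\Gamma_s=\{|w|=e^s\}\subset S'$ is a $1$-manifold on which $\varphi$ is a local coordinate.
Let $l(s)=\int_{\Gamma_s}|dz|$, and write $z'=dz/d(\log w)$. By the Cauchy--Schwarz inequality,
$$\int_0^T l(s)\,ds=\int_{S'}|z'|\,ds\,d\varphi
\le\Bigl(\pi\int_{S'}\sigma_1\Bigr)^{1/2}\Bigl(\frac{2\pi T}{a-\eps}\int_{S'}\sigma_2\Bigr)^{1/2}
\le\pi K\sqrt{\frac{2T}{a-\eps}} .$$
So for $T$ large the set where $l(s)\ge1-r$ has measure at most $\eps T/a$.

Take $s$ with $l(s)<1-r$. As $S$ is not vertical, some component of $\Gamma_s$ has a
point with $|z|\le r$. That component stays in $\{|z|\le r+l(s)\}$, so it is compact, and therefore $w$ maps it onto
the circle $|w|=e^s$. It follows that
$$\int_{S\cap P}\sigma_2\ge(a-\eps)(1-\eps/a)\ge a-2\eps .$$
Finally, $\omega(S)\ge\int_{S\cap P}(\sigma_1+\sigma_2)$ because $J$ is tame.
\end{proof}

\section{Moving points into the polydisc}

Keep the notation of section $4$, with $T$ as in lemma~\ref{dichotomy} and $J$ adapted.
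Consider $J$-cycles $Z_1,\dots,Z_L$ and pairwise disjoint finite sets $X_m\subset Z_m$. Put
$$C_m=[Z_1]+\dots+[Z_m],\qquad k_m=|X_1|+\dots+|X_m|,\qquad e_m=|X_m\cap\Lambda|,$$
with $C_0=0$ and $k_0=0$. We call these data a {\it flag} if:
\begin{itemize}
\item[(F1)] every $J$-cycle of class $C_m$ containing $X_m$ is the sum of $Z_m$ and a $J$-cycle;
\item[(F2)] $C_L$ is nef, $C_L\cdot C_L>0$ and $k(C_L)=k_L$;
\item[(F3)] $\omega(Z_m)<a-2\eps$ whenever $e_m>0$.
\end{itemize}

\begin{lemma}\label{splitting}
Given a flag, let $x_m(t)$, $t\in[0,L]$, be continuous paths of $|X_m|$-tuples of points, with $x_m(t)=X_m$ for
$t\le m-\frac12$. There is a compact connected set $\K$ of pairs $(t,S)$, with $S$ a $J$-cycle of class $C_L$, which projects onto
$[0,L]$ and satisfies, for $0\le m\le L$:
\begin{itemize}
\item[$(*_m)$] if $t<m+\frac12$, then $S_m=S-Z_{m+1}-\dots-Z_L$ is a $J$-cycle containing $x_1(t),\dots,x_m(t)$.
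\end{itemize}
\end{lemma}

\begin{proof}
We show by descending induction on $\mu$ that $(*_m)$ can be achieved for all $m\ge\mu$, even when the paths
$x_1,\dots,x_\mu$ are arbitrary. For $\mu=L$ this is proposition~\ref{continuum}.

Assume the statement for $\mu$. Let $x_1,\dots,x_{\mu-1}$ be arbitrary, and let the other paths be as in the lemma.
Suppose first that $x_1,\dots,x_{\mu-1}$ avoid $Z_\mu$, and take the set $\K$ given by the inductive hypothesis.
For $t<\mu-\frac12$ the cycle $S_\mu$ contains $X_\mu$, so $S_{\mu-1}=S_\mu-Z_\mu$ is a $J$-cycle by (F1).
It contains $x_1(t),\dots,x_{\mu-1}(t)$, since these points lie on $S_\mu$ and not on $Z_\mu$.

In general, approximate $x_1,\dots,x_{\mu-1}$ by paths avoiding $Z_\mu$, which has codimension $2$, and take
a Hausdorff limit of the resulting sets. The conditions $(*_m)$ survive in the limit, because each imposes a closed
condition on an open range of $t$.
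\end{proof}

\begin{proposition}\label{obstruction}
Suppose that a flag satisfies $\omega(C_L)\le K$ and $\omega(C_L)<(1-\eps)k_L$. Then for some $1\le m\le L$,
$$a-2\eps\le\omega(C_m)-(1-\eps)(k_{m-1}+e_m).$$
\end{proposition}

\begin{proof}
Suppose that this fails for every $m$. Note first that (F3) and lemma~\ref{dichotomy} give
\begin{equation}\label{Zm}
\nu(Z_m)\ge(1-\eps)e_m .
\end{equation}

Choose paths $x_m$ as follows. The points of $X_m\cap\Lambda$ never move. The other points of $X_m$ move only during
$[m-\frac12,m]$, and end in $\Lambda$. The $k_L$ final positions are distinct. Let $\K$ be given by
lemma~\ref{splitting}, and let $\K_m$ be its part over $[m-1,m]$.

On $\K_m$ the cycle $S_m$ has class $C_m$ and contains at least $k_{m-1}+e_m$ distinct points of $\Lambda$. Therefore
\begin{equation}\label{iff}
S_m\text{ is vertical}\quad\Longleftrightarrow\quad\nu(S_m)\ge(1-\eps)(k_{m-1}+e_m).
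\end{equation}
The forward implication is part (1) of lemma~\ref{dichotomy}. The converse follows from part (2) and our supposition.
Call a point of $\K_m$ {\it good} if these conditions hold. The left condition is open and the right one is closed, so
the good points are open and closed in $\K_m$.

The definitions on $\K_m$ and $\K_{m+1}$ agree at $t=m$. Indeed, if $S_{m+1}$ is vertical, so is its subcycle $S_m$.
If $S_m$ is vertical, then $\nu(S_m)\ge(1-\eps)k_m$, because at this time $S_m$ contains $k_m$ points of $\Lambda$.
Adding (\ref{Zm}) for $Z_{m+1}$ and using (\ref{iff}), we see that $S_{m+1}$ is vertical.

So the good points are open and closed in the connected set $\K$. At $t=0$ the cycle $S_0$ has class zero, hence is empty.
Thus $S_1=Z_1$, and such a point is good by (\ref{Zm}). All points of $\K$ are therefore good. At $t=L$ we obtain a
vertical cycle of class $C_L$ through $k_L$ points of $\Lambda$. Its area is at least $(1-\eps)k_L$, a contradiction.
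\end{proof}

\section{Straightening double points}\label{straighten}

We turn to the construction of embeddings. Let $X$ be a polydisc, a ball, or an ellipsoid with coprime integer parameters, and let
$(M,\omega,D_\infty)$ be its compactification from the first two paragraphs of section $2$. Let $Y_0,Y_1,\dots,Y_q$ be distinct
irreducible complex curves, none contained in $D_\infty$ and all avoiding the orbifold points. Assume that the only singularities of
$D_\infty\cup\bigcup Y_i$ in the smooth part of $M$ are ordinary double points, and that the normalization of each $Y_i$
has normal bundle of nonnegative degree.

Let $\Sigma$ be the disjoint union of the normalizations $\Sigma_i$, and let $\pr:N\to\Sigma$ be the normal bundle. The
points of $\Sigma$ lying over double points will be called {\it marked}. For a Hermitian metric and connection on $N$,
let $\rho$ be $\pi$ times the squared norm, and let $\gamma$ be the connection form, normalized to have integral $1$ on the circles.
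Then $d\gamma=-\pr^*\kappa$, where the integral of $\kappa$ over $\Sigma_i$ is the degree of $N$ there.

\begin{lemma}\label{neighborhood}
After deforming the $Y_i$ through symplectic surfaces near the double points, there are an area form $\sigma$ on $\Sigma$,
a metric and connection on $N$, a number $\eta>0$, and an immersion $\Phi:\{\rho<\eta\}\to M$ extending
$\Sigma\to\bigcup Y_i$, such that:
\begin{itemize}
\item $\Phi^*\omega=\pr^*\sigma+d(\rho\gamma)$;
\item $\kappa\ge0$, and $\kappa$ is supported in one small disc on each $\Sigma_i$, away from the marked points;
\item each double point has a Darboux chart $\{\pi|z_1|^2<\eta,\ \pi|z_2|^2<\eta\}$ whose axes are the two branches,
and over a disc around each marked point $\Phi$ is this chart, in a flat trivialization of $N$;
\item $\Phi$ is injective except where two such discs give the same chart, and its image meets $D_\infty$ only inside these charts.
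\end{itemize}
\end{lemma}

\begin{proof}
At a double point choose Darboux coordinates in which one branch is $\{z_2=0\}$. If a branch belongs to $D_\infty$, use that one.
The other branch is a symplectic graph $z_1=u(z_2)$ meeting the first positively. The radial rescaling in the proof of
\cite[Lemma 6.1]{HI} deforms it, through symplectic graphs and in an arbitrarily small neighborhood, until
$u=0$ near the origin; compare \cite[Lemma 2.3]{Gompf}.

The charts now trivialize $N$ near the marked points. As the degrees are nonnegative, there is a connection with curvature as
stated, and a gauge transformation makes it trivial in these trivializations. Choose an immersion of a
neighborhood of the zero section that agrees with the charts and is symplectic along the zero section. The usual proof of the
symplectic neighborhood theorem corrects it without changing it near the marked points, because the primitive
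obtained by radial integration vanishes there. The last property holds once $\eta$ is small.
\end{proof}

\section{Inflating a nodal curve}

All our embeddings come from the next statement.

\begin{proposition}\label{inflation}
In the situation of section $6$, suppose that $Y_0$ has $\delta$ nodes and that $[\omega]$ is Poincar\'e dual to
$Y_0+\sum_{i\ge1}t_iY_i$, with real $t_i\ge0$. Put
$$a=\delta+\sum_{i\ge1}t_i\,Y_0\cdot Y_i .$$
If $a>0$, then $P(1,a)\preceq X$.
\end{proposition}

\begin{proof}
Put $t_0=1$ and apply lemma~\ref{neighborhood}.

\vskip5pt
\noindent
{\bf The inflated forms.}

\noindent
Let $f(\rho)$ be a smooth nondecreasing function, proportional to $\rho$ near $0$ and equal to $1$ for $\rho\ge\eta/2$. The form
$$d\bigl((f-1)\gamma\bigr)=f'\,d\rho\wedge\gamma+(1-f)\pr^*\kappa$$
extends smoothly over the zero section and is a Thom form for $N$. Multiply it by $t_i$ over $\Sigma_i$ and push it forward by $\Phi$,
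summing over the sheets. This gives a closed form $\tau$ cohomologous to $\omega$. Let $\omega_t=\omega+t\tau$ for $t\ge0$.

Where only the sheet over $\Sigma_i$ is present,
$$\omega_t=\pr^*\bigl(\sigma-\rho\kappa+tt_i(1-f)\kappa\bigr)+(1+tt_if')\,d\rho\wedge\gamma .$$
In a chart where $\{z_2=0\}\subset Y_i$ and $\{z_1=0\}\subset Y_j$, possibly with $i=j$,
\begin{equation}\label{overlap}
\omega_t=\bigl(1+tt_jf'(\pi|z_1|^2)\bigr)dA_1+\bigl(1+tt_if'(\pi|z_2|^2)\bigr)dA_2 ,
\end{equation}
where $dA_1,dA_2$ are the Euclidean area forms. If the second branch lies in $D_\infty$, the same formula holds with $t_j=0$.
Thus $\omega_t$ is symplectic for all $t\ge0$. Also $D_\infty$ is $\omega_t$-symplectic, and its symplectic normal bundle does not depend on $t$.

\vskip5pt
\noindent
{\bf The polydisc.}

\noindent
Among the discs around marked points of $\Sigma_0$, select those at intersections with $Y_1,\dots,Y_q$, and
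exactly one of the two at each node of $Y_0$. Since $\Sigma_0$ is connected, we can join the selected discs by thin bands into one
disc $U$ that avoids the unselected discs and the support of $\kappa$. Over $U$ the map $\Phi$ is an embedding whose image misses
$D_\infty$.

Trivialize $N$ over $U$ by the flat connection. On each selected disc this differs from the chart by a constant rotation. By (\ref{overlap}),
$\Phi^*\omega_t$ is then a split form on $U\times\{\rho<\eta\}$. The second factor has area $\eta+t$. In the first
factor, a selected disc crossed by a branch of $Y_j$ has gained area $tt_j$, so $U$ has area greater than $ta$. Hence $P(t,ta)$
embeds in $(M\setminus D_\infty,\omega_t)$.

\vskip5pt
\noindent
{\bf Returning to $\omega$.}

\noindent
The forms $\hat\omega_t=\omega_t/(1+t)$ are cohomologous, with derivative $(\tau-\omega)/(1+t)^2$. Choose $\xi$ with
$d\xi=\tau-\omega$. We may assume that $\xi$ vanishes on the symplectic normal bundle of each component of $D_\infty$.
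To arrange this, first make $-\xi$ the radial Liouville form near the double point of $D_\infty$, if there is one. Then subtract the
differential of a function that vanishes on $D_\infty$ and has the appropriate normal derivative. In orbifold charts
all choices are made invariantly.

The Moser vector field of $\xi/(1+t)^2$ is then tangent to $D_\infty$. Its flow identifies
$(M\setminus D_\infty,\hat\omega_t)$ with the interior of $X$. So $P(1,a)$ embeds in $(1+1/t)X$ for every $t>0$.
\end{proof}

\section{Lengths of polydiscs}

\begin{theorem}\label{thm_polydisc}
Let $1\le A\le B$ and $A=n+\theta$, with $n\in\Z$ and $0\le\theta<1$. If $n=1$, then $\ell(P(A,B))=B$. If $n\ge2$, then
$$P\bigl(1,n(B-1)+\theta\bigr)\preceq P(A,B)\qquad\text{and}\qquad\ell(P(A,B))\le n(B-1)+n\theta .$$
\end{theorem}

\begin{proof}
For $n=1$ the lower bound is given by inclusion. For $n\ge2$ let $Y_0$ be the graph of a generic rational function of degree $n$,
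in the class $F+nG$. Let $Y_1$ and $Y_2$ be generic spheres in the classes $F$ and $G$. Then
$BF+AG=Y_0+(B-1)Y_1+\theta Y_2$, with $Y_0\cdot Y_1=n$ and $Y_0\cdot Y_2=1$. Proposition~\ref{inflation} gives the embedding.

For the upper bounds we show that if $P(1,a)$ embeds in the interior of $P(A,B)$ and $a>B$, then
\begin{equation}\label{goal}
a\le n(A+B-n-1)=n(B-1)+n\theta .
\end{equation}
This suffices. Multiplying $A$ and $B$ by a number slightly larger than $1$ does not change $n$, and the right side of (\ref{goal}) is
less than $B$ for $n=1$ and at least $B$ for $n\ge2$.

We have $k(pF+qG)=(p+1)(q+1)-1$. Let $C_1,\dots,C_L$ be obtained from $0$ by adding $F$ a total of $n-1$ times, then adding $G$ a total of
$n$ times, and then adding $F$ repeatedly. Since $A<n+1$, we can stop at a class $C_L=pF+nG$ with $p\ge n$ and
$\omega(C_L)<k(C_L)$. Put $K=\omega(C_L)$, and take $\eps$ so small that $K<(1-\eps)k(C_L)$ and $B<a-2\eps$.

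Choose an adapted $J$ on $S^2\times S^2$ that is generic outside $P$. No closed curve lies in $P$, so every simple $J$-sphere has
$c_1>0$, and hence $c_1\ge2$ by parity. Spheres in the classes $F$ and $G$ therefore cannot break, and each of these classes gives a foliation
by embedded $J$-spheres \cite{Gromov, McDuff_Salamon}.

Pick distinct points $p_1,\dots,p_L\in\Lambda$, and let $Z_m$ be the leaf through $p_m$ in the class $C_m-C_{m-1}$. Let $X_m$
consist of $p_m$ and $C_m\cdot Z_m$ further points of $Z_m$ outside $P$, with no point used twice. A cycle of class $C_m$ containing $X_m$
meets $Z_m$ in more than $C_m\cdot Z_m$ points, so it has $Z_m$ as a component. This is (F1). Condition (F2) holds because
$k(C_m)-k(C_{m-1})=C_m\cdot Z_m+1$, and (F3) because $\omega(Z_m)\le B$.

Apply proposition~\ref{obstruction} with $e_m=1$, and let $\eps\to0$. For some $m$,
$$a\le\omega(C_m)-k(C_{m-1})-1 .$$
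The right side equals
$$\begin{array}{lll}
p(A-1) & \text{if } C_m=pF, & 1\le p\le n-1,\\[2pt]
(n-1)A+q(B-n) & \text{if } C_m=(n-1)F+qG, & 1\le q\le n,\\[2pt]
nB-p(n+1-A) & \text{if } C_m=pF+nG, & p\ge n.
\end{array}$$
As $n\le A\le B$, the first two are at most $(n-1)A+n(B-n)\le n(A+B-n-1)$. The third is largest at $p=n$, where it equals $n(A+B-n-1)$.
\end{proof}

\begin{theorem}\label{thm_ball}
For $R\ge1$, with $d$ ranging over positive integers,
$$\max_{d\le R}\Bigl(dR-\frac{d(d+3)}2+1\Bigr)\le\ell(B^4(R))\le
\max\Bigl\{R,\ \max_d\Bigl(dR-\frac{d(d+1)}2-1\Bigr)\Bigr\}.$$
\end{theorem}

\begin{proof}
Let $Y_0$ be a generic rational plane curve of degree $d\le R$. It has $(d-1)(d-2)/2$ nodes and normal degree $3d-2$.
Let $Y_1$ be a generic line and $t_1=R-d$. Proposition~\ref{inflation} gives the length
$$\frac{(d-1)(d-2)}2+d(R-d)=dR-\frac{d(d+3)}2+1 .$$

The upper bound is continuous in $R$, so we may assume that $P(1,a)$ embeds in $\C P^2$ with $\omega(H)=R<a$.
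Take $C_m=mH$, so that $k(C_m)=m(m+3)/2$. Choose $L$ with $K=LR<k(C_L)$, then $\eps$ small, and then an adapted $J$.
Any two distinct points lie on an embedded $J$-sphere of class $H$ \cite{Gromov}. Choose $L$ disjoint pairs of points in $\Lambda$, and let
$Z_m$ be the sphere through the $m$th pair. Let $X_m$ consist of this pair and $m-1$ further points of $Z_m$ outside $P$.
As before this is a flag, now with $e_m=2$. Letting $\eps\to0$ in proposition~\ref{obstruction}, we find $m$ with
$$a\le mR-\frac{(m-1)(m+2)}2-2=mR-\frac{m(m+1)}2-1 . \qedhere$$
\end{proof}

For real $\alpha,\beta>0$, let $0=c_0\le c_1\le c_2\le\cdots$ be the numbers $i\beta+j\alpha$, for $(i,j)\in\Z_{\ge0}^2$,
listed with repetitions.

\begin{theorem}\label{thm_ellipsoid}
For all $\alpha,\beta>0$,
\begin{equation}\label{ell_bound}
\ell(E(\alpha,\beta))\le1+\max_{m\ge1}\,(c_m-m).
\end{equation}
If $\alpha,\beta\ge2$ are coprime integers and $g=(\alpha-1)(\beta-1)/2$, then $g\le\ell(E(\alpha,\beta))\le g+1$.
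\end{theorem}

\begin{proof}
Since $c_m=O(\sqrt m)$, the right side of (\ref{ell_bound}) is continuous in $(\alpha,\beta)$. So we may assume that $\alpha,\beta$ are
rational and that $P(1,a)$ embeds in the interior of the ellipsoid.

List $\Z_{\ge0}^2$ as $u_0,u_1,\dots$ in order of increasing $i\beta+j\alpha$, breaking ties by $i$. Let $\Delta_m$ be the
convex hull of $u_0,\dots,u_m$. It contains no other lattice points, and $u_m$ is one of its vertices. For $m\ge1$ choose a primitive
integer vector $v_m$ whose maximum on $\Delta_m$ is attained only at $u_m$. Fix $L$ such that $\Delta_L$ has interior and $c_L<L$.

Take a smooth complete fan containing $v_1,\dots,v_L$ and both normals to every edge of $\Delta_1,\dots,\Delta_L$ and of the triangle $\Omega$ of
section $2$. Let $\Omega'$ be a polygon with this normal fan which contains the origin. Let $M$ be the toric surface with moment
polygon $\Omega+\zeta\Omega'$, where $\zeta>0$ is small. Then $P(1,a)$ embeds in $M\setminus\bigcup D_v$. Write $h_m=h_{\Delta_m}$ and
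$C_m=C_{\Delta_m}$. By Riemann--Roch, $k(C_m)=m$. Since $h_m(-1,0)=h_m(0,-1)=0$,
$$\omega(C_m)\longrightarrow h_m(\beta,\alpha)=c_m\qquad\text{as }\zeta\to0 .$$

Put $K=\omega(C_L)$, and take $\zeta$ and $\eps$ so small that $K<(1-\eps)L$. Choose an adapted $J$ that is the integrable
structure near $\bigcup D_v$. Let
$$Z_m=\sum_v\bigl(h_m(v)-h_{m-1}(v)\bigr)D_v ,$$
and let $X_m$ be a single point of $D_{v_m}$, a different one for each $m$. Then $e_m=0$, and (F2) and (F3) hold.

To check (F1), write a $J$-cycle of class $C_m$ through $X_m$ as $S'+\sum n_vD_v$, where no $D_v$ is a component of $S'$.
Because $C_m\cdot D_{v_m}=0$, positivity of intersections forces $n_{v_m}>0$. It also gives $S'\cdot D_v\ge0$ for all $v$.
So $h_m(v)-n_v=h_{\Delta'}(v)$ for a lattice polygon $\Delta'\subset\Delta_m$ that does not contain $u_m$. Hence
$\Delta'\subset\Delta_{m-1}$, that is, $n_v\ge h_m(v)-h_{m-1}(v)$ for all $v$. This proves (F1).
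Proposition~\ref{obstruction}, with $\eps,\zeta\to0$, now gives $a\le c_m-(m-1)$ for some $m$, which is (\ref{ell_bound}).

\vskip5pt
Now let $\alpha,\beta\ge2$ be coprime integers. By Sylvester's theorem, exactly $g$ nonnegative integers are not of the form
$i\beta+j\alpha$. So at least $c_m-g$ terms of the sequence are smaller than $c_m$. Thus $c_m-m\le g$, and $\ell\le g+1$.

For the lower bound, let $Y_0\subset\C P(1,\alpha,\beta)$ be the closure of the curve $T_\beta(x)=T_\alpha(y)$, where $T_k$
is the Chebyshev polynomial of degree $k$ and $x,y$ have weights $\alpha,\beta$. It has weighted degree $\alpha\beta$. It meets
$D_\infty$ once, transversely, at a smooth point, and so it is irreducible. The critical points of $T_k$ are nondegenerate, with values
alternating between $1$ and $-1$, and one of $\alpha-1$, $\beta-1$ is even. Hence the singularities of $Y_0$ are exactly $g$ nodes.
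Its normal degree is $\alpha\beta-2g=\alpha+\beta-1>0$. Proposition~\ref{inflation}, with no other curves, gives $P(1,g)\preceq E(\alpha,\beta)$.
\end{proof}

This completes the proof of theorem~\ref{intro_main}. Theorem~\ref{intro_ball} follows by some arithmetic.

\begin{corollary}\label{no_filling}
Let $a\ge1$. Then $\sqrt{2a}+\frac12<R(a)<\sqrt{2a}+\frac32$. The polydisc $P(1,a)$ fills no ellipsoid, and it fills $P(A,B)$, with $A\le B$,
only if $(A,B)=(1,a)$.
\end{corollary}

\begin{proof}
Choose $d\ge1$ with $d(d-1)/2\le a-1\le d(d+1)/2$, and put $R=(a-1)/d+(d+3)/2$. Then $R\ge d$, so $R(a)\le R$ by the construction in
theorem~\ref{thm_ball}. Moreover
$$\Bigl(R-\frac32\Bigr)^2=\Bigl(\frac{a-1}d-\frac d2\Bigr)^2+2(a-1)\le\frac14+2(a-1)<2a .$$

By the upper bound in theorem~\ref{thm_ball}, either $R(a)\ge a$ or, for some $d$,
$$R(a)\ge\frac{a+1}d+\frac{d+1}2\ge\sqrt{2a+2}+\frac12 .$$
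For $a\ge3$ both alternatives give $R(a)>\sqrt{2a}+\frac12$. For $1\le a\le3$ this follows from the known bound
$R(a)\ge\min(1+a,3)$ of \cite{Beyond, Hind_Lisi}.

Suppose that $P(1,a)$ fills $P(A,B)$, so that $a=AB$. Nonsqueezing gives $A\ge1$. If $A\ge2$, theorem~\ref{thm_polydisc} gives
$a<nB\le AB$, which is impossible. If $A<2$, it gives $a\le B$, so $A=1$ and $B=a$.

Finally, suppose that $P(1,a)$ fills $E(\alpha,\beta)$ with $\alpha\le\beta$, so that $a=\alpha\beta/2$. Gutt and Hutchings \cite{GH}
showed that $P(1,1)\preceq E(\alpha,\beta)$ only if $1/\alpha+1/\beta\le1$. Hence $\alpha>1$ and $a\ge2$, and so
$\beta\ge R(2)=3$. For $c=c_m$, the number of terms of the sequence smaller than $c$ is at most $m$. Therefore
$$m\ge\sum_{i\ge0}\frac{\max(c-i\beta,0)}\alpha\ge\frac{c^2}{2\alpha\beta}+\frac c{2\alpha},$$
where the last step is the trapezoid rule for a convex function. Substituting in (\ref{ell_bound}) and maximizing over $c$,
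$$a\le1+\frac{\alpha\beta}2\Bigl(1-\frac1{2\alpha}\Bigr)^2\le\frac{\alpha\beta}2-\frac{3\beta}8+1<\frac{\alpha\beta}2 ,$$
a contradiction.
\end{proof}

\section{Relations with embedded contact homology}

The numbers $c_m$ are the ECH capacities of the ellipsoid \cite{Quantitative}, and the passage from $\Delta_m$ to $\Delta_{m-1}$ is
the corner rounding of Hutchings and Sullivan \cite{HS}. Monotonicity of ECH capacities compares, for each $m$ separately, the least
area needed to pass through $m$ points. Inequality (\ref{ell_bound}) uses a connected family of curves instead. It says that for some
$m$ the capacity $c_m$ must cover one long disc and $m-1$ short discs at the same time.

The number $g$ in theorem~\ref{thm_ellipsoid} counts the interior lattice points of the moment triangle. For an integer $R\ge2$ the
lower bound in theorem~\ref{thm_ball} is $(R-1)(R-2)/2+1$, which is one more than the corresponding count for the ball.

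We do not know whether the lower bounds in theorems~\ref{thm_polydisc} and \ref{thm_ball} are always exact. For the ball this would say that
$$R(a)=\min_{d\ge1}\Bigl(\frac{a-1}d+\frac{d+3}2\Bigr),$$
which agrees with the values found in \cite{Hind_Lisi, Beyond, CN}. Our obstruction falls short of this formula because $d+1$
points are needed to split a line off a curve of degree $d$, and we can prescribe only two of them on the core $\Lambda$.

\end{document}
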